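\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Late}{\mathcal{L}}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem{obs}[thm]{Observation}
\newtheorem{question}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Mean-field percolation in groups of large growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $d_0$ such that critical Bernoulli bond percolation satisfies the triangle condition on every vertex-transitive graph whose volume growth has degree larger than $d_0$. In particular, the critical behavior is mean-field on every Cayley graph of every finitely generated group that is not virtually nilpotent, and on every Cayley graph of $\Z^d$ with $d>d_0$. The proof rests on a substitute for the switching lemma that holds for percolation on any graph, and on the structure of approximate groups.

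\medskip
\noindent{\bf MSC classes:} 60K35, 20F69, 82B43
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group has many Cayley graphs, and they share their large-scale geometry. Since the work of I.~Benjamini and O.~Schramm \cite{BS96}, a main aim of percolation theory on groups has been to show that the nature of the phase transition is decided by this geometry and not by the generating set. In this paper we study the critical exponents from this point of view.

Let $\Gamma$ be a \emph{transitive graph}, by which we mean an infinite, connected, locally finite, vertex-transitive graph, and fix a vertex $o$. In \emph{Bernoulli bond percolation}, each edge is open with probability $p$, independently of the others. We write $x\lra y$ if $x$ and $y$ are joined by an open path, and $\Cl$ for the cluster of $o$. The \emph{critical parameter} $p_c$ is the infimum of those $p$ for which $\Cl$ is infinite with positive probability. The \emph{two-point function}, the \emph{susceptibility} and the \emph{triangle diagram} are
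\[
\begin{gathered}
\tau_p(x,y):=\Prob_p(x\lra y),\qquad \chi_p:=\sum_x\tau_p(o,x),\\
\nabla_p:=\sum_{x,y}\tau_p(o,x)\tau_p(x,y)\tau_p(y,o).
\end{gathered}
\]
The \emph{triangle condition} $\nabla_{p_c}<+\infty$ of M.~Aizenman and C.~M.~Newman \cite{AN84} forces the critical exponents to be those of a regular tree. It is expected to hold as soon as the \emph{growth degree}
\[
\dim\Gamma:=\limsup_{r\to\infty}\frac{\log \#B(o,r)}{\log r}\in[1,+\infty]
\]
exceeds six.

\begin{conj}[folklore]\label{conj:main}
If $\Gamma$ is a transitive graph with $\dim\Gamma>6$, then $\nabla_{p_c}<+\infty$.
\end{conj}

Earlier results are of two kinds. The first kind is perturbative. T.~Hara and G.~Slade \cite{HS90} proved the triangle condition for the standard Cayley graph of $\Z^d$ with $d$ large, and for sufficiently spread-out Cayley graphs of $\Z^d$ with $d>6$. R.~Fitzner and R.~van der Hofstad \cite{FH17} reached $d\ge 11$ for the standard graph; see also \cite{DMPS26} for a recent approach. These arguments need the model to be close to a random walk already at short distances. They do not cover all generating sets of $\Z^d$ for any $d$.

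The second kind uses non-amenability. After work of R.~H.~Schonmann \cite{Sch01} and G.~Kozma \cite{Koz11}, among others, T.~Hutchcroft treated non-unimodular graphs \cite{Hut20a} and hyperbolic graphs \cite{Hut19}. I.~Choi and D.~Seo \cite{CS25} treated every Cayley graph of an acylindrically hyperbolic group. A recent preprint of OpenAI \cite{OAI26a} covers all non-amenable quasi-transitive graphs and settles the nonuniqueness conjecture of \cite{BS96}. The last three works show that $\tau_{p_c}$ is a bounded operator on $\ell^2$, which is false on every amenable graph.

For general amenable groups the literature gives much less. The size of a critical cluster has a polynomially decaying tail under exponential growth \cite{Hut20b}. Critical clusters are finite on certain groups of intermediate growth \cite{HH21} and, by another recent preprint \cite{OAI26b}, whenever $p_c<1$. Neither statement identifies an exponent.

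Our main result is Conjecture \ref{conj:main} with $6$ replaced by an absolute constant.

\begin{theorem}\label{thm:main}
There exists $d_0<+\infty$ such that $\nabla_{p_c}<+\infty$ on every transitive graph $\Gamma$ with $\dim\Gamma>d_0$. In particular, the triangle condition holds on every Cayley graph of every finitely generated group that is not virtually nilpotent.
\end{theorem}

The second sentence follows from the first by Gromov's theorem \cite{Gro81}. Besides the non-amenable groups, Theorem \ref{thm:main} applies, for an arbitrary finite generating set, to:
\begin{itemize}
\item all amenable groups of exponential growth;
\item all groups of intermediate growth, such as Grigorchuk's group;
\item $\Z^d$ for $d>d_0$, and all virtually nilpotent groups of growth degree larger than $d_0$.
\end{itemize}
By the known consequences of the triangle condition (\cite{AN84}, \cite{BA91}; for transitive graphs see \cite{Sch01}, \cite[Section 7]{Hut20a} and \cite{Hut22}), every graph in Theorem \ref{thm:main} satisfies
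\begin{align*}
\chi_p&\asymp(p_c-p)^{-1} & p&\nearrow p_c,\\
\Prob_p(\#\Cl=+\infty)&\asymp p-p_c & p&\searrow p_c,\\
\Prob_{p_c}(\#\Cl\ge n)&\asymp n^{-1/2} & n&\nearrow+\infty.
\end{align*}

We deduce Theorem \ref{thm:main} from a stronger decay estimate.

\begin{theorem}\label{thm:lq}
For each $q>1$ there exists $d(q)<+\infty$ such that every transitive graph $\Gamma$ with $\dim\Gamma>d(q)$ satisfies
\[
\sum_x\tau_{p_c}(o,x)^q<+\infty.
\]
In particular, if $\Gamma$ has superpolynomial growth, the sum converges for every $q>1$.
\end{theorem}

The range $q>1$ is optimal, since $\chi_{p_c}=+\infty$ on every transitive graph \cite{AN84}. The probabilistic input for Theorem \ref{thm:lq} is a family of inequalities that hold on all graphs, with absolute constants. The simplest one is the following.

\begin{theorem}\label{thm:ineq}
Consider independent bond percolation, with arbitrary edge probabilities, on a countable locally finite graph. For all vertices $x,y$ and every function $\sigma\ge0$ on the vertices,
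\[
\Big(\sum_u\tau(x,u)\sigma(u)\tau(u,y)\Big)^2\le 2^{15}\,\tau(x,y)\sum_{u,v}\tau(x,u)\sigma(u)\tau(u,v)\sigma(v)\tau(v,y).
\]
\end{theorem}

For the Ising model, an inequality of this form follows from the switching lemma for random currents (\cite{GHS70}, \cite{Aiz82}; see the appendix of \cite{ADC21}). That lemma was our model, and Proposition \ref{prop:switch} is a version of it for percolation, up to constant factors. The closest earlier work on percolation is that of N.~Gladkov \cite{Gla24}. He used depth-first search to show that the probability that $x,u,y$ lie in one cluster is at most $\sqrt{8\tau(x,u)\tau(u,y)\tau(x,y)}$. We take from him the idea of squaring a conditional connection probability along such a search. Approximate groups have been applied to other questions about percolation in \cite{HT25} and \cite{EH23}. Our proofs do not use \cite{OAI26a} or \cite{OAI26b}.

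\subsection{A guide to the proof}

Sections \ref{section:prob} and \ref{section:approx} list the results that we quote. Subsection \ref{subsection:intuition} explains the strategy on examples. The proof then has four steps.
\begin{enumerate}
\item Section \ref{section:switch} proves the switching lemma. It involves no group theory and can be read on its own.
\item Section \ref{section:level} shows that the dominant level set of $\tau_p$ has a large part in one coset of an essentially nilpotent subgroup $H$.
\item Section \ref{section:harnack} proves a Harnack inequality: moving a typical point of this level set by a fixed group element lowers $\tau_p$ by at most a factor that does not depend on the element.
\item Section \ref{section:proof} concludes that, if $\tau_{p_c}$ decays slowly, then $H$ has finite index.
\end{enumerate}
Readers interested only in Cayley graphs may read every integral as a sum over a discrete group.

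\subsection{Discussion}

We do not reach the conjectured threshold. Our constant $d_0$ is in fact ineffective, because it comes from the theorem of Breuillard, Green and Tao. Among groups, what remains of Conjecture \ref{conj:main} is the case of virtually nilpotent groups of growth degree between $7$ and $d_0$.

\begin{question}
Can one give an explicit $d_0$ of moderate size, at least for Cayley graphs of $\Z^d$?
\end{question}

We have not tried to optimize Theorem \ref{thm:ineq}. It also holds in low dimensions, where its constant may be of interest.

\begin{question}
What is the best constant in Theorem \ref{thm:ineq}, and what does it imply about the critical two-point function on $\Z^3$?
\end{question}

\section{Preliminaries I: Probability theory}\label{section:prob}

\subsection{Basic facts and conventions}

Harris' inequality \cite{Har60} says that increasing events are positively correlated under a product measure. It gives
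\begin{equation}\label{eqn:harris}
\tau(x,z)\ge\tau(x,y)\tau(y,z).
\end{equation}
The kernel $\tau$ is positive semidefinite, because $\sum_{x,y}f(x)f(y)1_{x\lra y}$ is a sum of squares, one for each cluster. We also use the following.

\begin{fact}\label{fact:perc}
Let $\Gamma$ be a transitive graph.
\begin{enumerate}
\item We have $p_c>0$, and $\chi_p<+\infty$ for $p<p_c$ \textup{(\cite{AB87}, \cite{DT16})}.
\item We have $\tau_p(x,y)\nearrow\tau_{p_c}(x,y)$ as $p\nearrow p_c$, since $\tau_p(x,y)$ is a supremum of continuous increasing functions of $p$.
\item If $\Aut(\Gamma)$ has a closed, transitive, unimodular subgroup, then there is almost surely at most one infinite cluster at $p_c$. \textup{(}There is none if $\Gamma$ is non-amenable \textup{\cite{BLPS99}}; for amenable $\Gamma$ see \textup{\cite{BK89}, \cite{GKN92}.)}
\item If $\Aut(\Gamma)$ is not unimodular, then $\tau_{p_c}$ is a bounded operator on $\ell^q$ for every $1<q<\infty$ \textup{\cite[Theorem 2.9]{Hut19}}.
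\end{enumerate}
\end{fact}

Item (4) contains Theorems \ref{thm:main} and \ref{thm:lq} in the non-unimodular case. Hence, outside Section \ref{section:switch}, we fix a closed, transitive, unimodular subgroup $G\le\Aut(\Gamma)$. For a Cayley graph we take the group itself.

We write $|\cdot|$ for the Haar measure on $G$ that gives mass $1$ to the stabilizer of $o$. It is invariant under left and right translations and under inversion. Moreover, $\int_Gf(go)\,dg=\sum_xf(x)$ for $f\ge0$. We let a group element $g$ stand for the vertex $go$, and put
\[
\|g\|:=d_\Gamma(o,go),\qquad \tau(g):=\tau_p(o,go),\qquad \tau(g,h):=\tau_p(go,ho)=\tau(g^{-1}h).
\]
Then $\int_G\tau=\chi_p$ and $\tau(g)\ge p^{\|g\|}$.

\subsection{Intuition and examples}\label{subsection:intuition}

This subsection is informal and is not used in the proofs.

If $\tau$ were the Green function of a random walk, then $\tau(x,u)\tau(u,y)$ would count the visits to $u$ of a path from $x$ to $y$. Longer chains would give the higher moments of the number of visits, and Theorem \ref{thm:ineq} would be the second moment method. So we look for a notion of ``visit'' in percolation.

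Membership in the cluster is the wrong notion. Take three points at comparable large distances in critical planar percolation, and let $\pi$ be the one-arm probability at that distance. The three points are connected with probability of order $\pi^3$, while $\tau(x,u)\tau(u,y)$ has order $\pi^4$. This suggests following a path from $x$ to $y$ and giving $u$ the \emph{square} of its chance of being attached to the path.

Now let $U$ be the set where $\tau$ is approximately $t$. Theorem \ref{thm:ineq} shows that the average of $\tau(u,v)$ over $u,v\in U$ is at least a constant times $t$; Inequality \ref{eqn:harris} would only give $t^2$. On a tree, this average comes from pairs of nearby points. If $\tau$ decays slowly, nearby pairs do not contribute enough. Then $u^{-1}v$ must lie in a set of size comparable to $U$ for a positive proportion of pairs, as it does in $\Z^2$. This produces an approximate group.

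That is not yet a contradiction. In $\Z^2\times G_1$, with $G_1$ large, we must exclude that critical clusters stay close to one copy of $\Z^2$ and behave as in the plane. A long path in that copy has many chances to step over to any other fixed copy. We count these steps by a second application of the second moment method. The result is that $\tau$ is comparable on as many copies as we like, and this makes its level sets too large.

\section{Preliminaries II: Approximate groups}\label{section:approx}

\begin{dfn}
A \emph{$K$-approximate subgroup} of a locally compact group is an open, relatively compact, symmetric set $A\ni id$ such that $A^2$ is covered by $K$ left translates of $A$.

An open subgroup $H$ is \emph{$k$-small} if it has a compact open normal subgroup $H_0$ such that $H/H_0$ is nilpotent of step at most $k$ and is generated by at most $k$ elements.
\end{dfn}

We quote three results. The first is T.~Tao's non-commutative Balog--Szemer\'edi--Gowers theorem. The second is due to E.~Breuillard, B.~Green and Tao. The third, due to P.~K.~Carolino, is not needed for Cayley graphs; we combine it with the second as R.~Tessera and M.~Tointon do in \cite{TT21}.

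\begin{thm}\label{thm:approx}
For each $K\ge1$ there exists $K'$ with the following properties.
\begin{enumerate}
\item \textup{\cite[Theorem 5.4]{Tao08}} Let $U$ be a nonempty, open, relatively compact subset of a unimodular locally compact group, with $\|1_{U^{-1}}*1_U\|_2^2\ge|U|^3/K$. Then $|U\cap Ab|\ge|U|/K'$ for some $K'$-approximate subgroup $A$ and some element $b$.
\item \textup{\cite[Theorem 1.6]{BGT12}} Every $K$-approximate subgroup of a discrete group is covered by $K'$ left cosets of a $K'$-small subgroup.
\item \textup{\cite[Theorem 1.9]{Car15}} Every $K$-approximate subgroup of a locally compact group is covered by $K'$ left cosets of a subgroup $L$ that has a compact normal subgroup $L_0$ such that $L/L_0$ is a Lie group.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:approx}
For each $K\ge1$ there exists $k$ such that the following holds. Let $U,Y\subseteq G$ be nonempty compact open sets with $|Y|\le K|U|$. Suppose that the set of pairs $(u,v)\in U\times U$ with $u^{-1}v\in Y$ has measure at least $|U|^2/K$. Then $|U\cap bH|\ge|U|/k$ for some $k$-small subgroup $H\le G$ and some $b\in G$.
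\end{cor}

\begin{proof}
Here ``bounded'' means bounded in terms of $K$. The measure of the set of pairs is $\int_Y1_{U^{-1}}*1_U$. The Cauchy--Schwarz inequality therefore gives $\|1_{U^{-1}}*1_U\|_2^2\ge|U|^3/K^3$. Let $A$ and $b$ be as in Theorem \ref{thm:approx}(1). It suffices to cover $A$ by boundedly many left cosets of a $k$-small subgroup $H$, with $k$ bounded. Indeed, $Ab$ is then covered by as many left cosets of $b^{-1}Hb$, and we take the one that contains the largest part of $U$. If $G$ is discrete, the cover is given by Theorem \ref{thm:approx}(2).

In general, take $L$ and $L_0$ as in Theorem \ref{thm:approx}(3). The subgroup $L$ is locally compact, hence closed. It is open because finitely many of its cosets cover an open set. Since $G$ is totally disconnected, the Lie group $L/L_0$ is discrete.

Put $A':=A^2\cap L$. The intersection of a left translate of $A$ with a left coset of $L$ lies in $aA'$ for any point $a$ of the intersection. Hence $A$ is covered by boundedly many left translates of $A'$. For the same reason, $(A')^2\subseteq A^4\cap L$ is covered by boundedly many translates of $A'$ by elements of $L$. So the image of $A'$ in $L/L_0$ is an approximate subgroup with bounded constant. Apply Theorem \ref{thm:approx}(2) to it, and let $H$ be the preimage of the resulting subgroup.
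\end{proof}

\begin{lem}\label{lem:index}
Let $H\le G$ and let $r\ge1$ be an integer.
\begin{enumerate}
\item If $H$ has infinite index, then $\{g:\|g\|\le r\}$ meets more than $r$ right cosets of $H$.
\item If $H$ is $k$-small and has finite index, then $\dim\Gamma\le d_k$, where $d_k<+\infty$ depends only on $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The symmetric set $S:=\{g:\|g\|\le1\}$ generates $G$, and elements of $S^r$ satisfy $\|g\|\le r$. If $HS^{j+1}=HS^j$, then $HS^j=G$. So either $HS^r=G$, or $HS^j$ gains a coset at each of the first $r$ steps.

(2) The group $H$ acts properly on $\Gamma$ with finitely many orbits. By the \v Svarc--Milnor lemma, $\Gamma$ is quasi-isometric to $H/H_0$. We can take for $d_k$ the growth degree of the free nilpotent group of rank $k$ and step $k$.
\end{proof}

\section{A switching lemma for percolation}\label{section:switch}

In this section $\Gamma$ is any countable, locally finite graph. Its edges are open independently, with arbitrary probabilities $p_e\in[0,1]$. Our aim is to show:

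\begin{prop}\label{prop:switch}
Suppose that all clusters are almost surely finite, and fix a vertex $x$. On an extension of the probability space there are random variables $\ell_u(y)\in[0,1]$, indexed by pairs of vertices and vanishing unless $x\lra y$, with the following properties.
\begin{enumerate}
\item For all $u,y$,
\[
\tfrac12\,\tau(x,u)\tau(u,y)\le\E[\ell_u(y)^2]\le16\,\tau(x,u)\tau(u,y).
\]
\item For all $u_1,\dots,u_k,y$, not necessarily distinct,
\[
\E\Big[\prod_{i=1}^k\ell_{u_i}(y)^2\Big]\le C_k\sum_{\pi}\tau(x,u_{\pi(1)})\,\tau(u_{\pi(1)},u_{\pi(2)})\cdots\tau(u_{\pi(k)},y).
\]
Here $\pi$ runs over the permutations of $\{1,\dots,k\}$, the constant $C_k$ depends only on $k$, and $C_2=2^{12}$.
\item For all $u,v,y$,
\[
\tau(x,u)\tau(u,v)\tau(v,y)\le8\,\E[\ell_u(y)^2\ell_v(y)^2]+128\,\tau(u,v)\,\E[\ell_u(y)\ell_v(y)].
\]
\end{enumerate}
\end{prop}

We first reduce the degrees. Replace each vertex $v$ of degree $j$ by a path $v_0v_1\cdots v_j$ whose edges are open with probability $1$. Attach the $i$-th edge of $v$ at $v_i$, and identify $v$ with $v_0$. This does not change connections between the original vertices. So we may and do assume that
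\begin{equation}\label{eqn:cubic}
\text{all degrees are at most $3$, and $x$ has degree at most $2$.}
\end{equation}
Under this assumption we prove the proposition for all vertices of the graph.

\subsection{Depth-first search in random order}

Give each vertex an independent, uniformly random ordering of its edges. To \emph{visit} a discovered vertex $z$, look at its ordering and go through the edges $zw$ in turn. If $w$ has already been discovered, do nothing. Otherwise inspect the edge. If it is open, declare $w$ discovered, call it a child of $z$, and complete the visit of $w$ before moving to the next edge of $z$. The search starts by discovering and visiting $x$.

The search builds a spanning tree, rooted at $x$, of the cluster $\Cl$ of $x$. For vertices of $\Cl$ we use the following notation.
\begin{itemize}
\item $z\preceq y$ means that $z$ is an ancestor of $y$, possibly $y$ itself. The parent of $z$ is $z^-$, and $u\wedge y$ is the last common ancestor of $u$ and $y$.
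\item $D_z$ is the set of vertices discovered strictly before $z$, and $\Cl_z:=\{y:z\preceq y\}$.
\end{itemize}
Let $\F_z$ be generated by the record of the search up to the discovery of $z$, before its ordering is looked at. If $z\notin\Cl$, we take the whole record. A random function $h\ge0$ on the vertices is \emph{adapted} if $h(z)$ is $\F_z$-measurable and vanishes for $z\notin\Cl$. We put $h^*(y):=\max_{z\preceq y}h(z)$ for $y\in\Cl$, and $h^*(y):=0$ otherwise. By convention $h(x^-)=0$.

\begin{obs}\label{obs:markov}
Condition on $\F_z$, on the event $z\in\Cl$. The uninspected edges, and the orderings at vertices outside $D_z$, have their original product law. No edge of $\Gamma\setminus D_z$ has been inspected. The visit of $z$ is the same search run in $\Gamma\setminus D_z$ from the root $z$, and this rooted graph satisfies Condition \ref{eqn:cubic}.

In particular, $\Cl_z$ is the cluster of $z$ in $\Gamma\setminus D_z$. The sets $\Cl_w$, for the children $w$ of $z$, are distinct clusters of $\Gamma\setminus(D_z\cup\{z\})$.
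\end{obs}

We now define
\[
a_u(z):=1_{z\in\Cl}\,\Prob(u\in\Cl\setminus D_z\mid\F_z),\qquad \ell_u(y):=a_u^*(y).
\]
Thus $\ell_u(y)$ is the largest chance that $u$ is still to be found, along the branch leading to $y$. Both $a_u$ and $\ell_u$ are adapted, and $a_u(u)=1$ when $u\in\Cl$.

Let $\tau^D$ be the two-point function of $\Gamma\setminus D$, extended by zero when an argument lies in $D$. For $z\in\Cl$ put
\[
\Delta_z(u,y):=\tau^{D_z}(u,y)-\tau^{D_z\cup\{z\}}(u,y).
\]
This vanishes if $u\in D_z$. Summing in the order of discovery, we obtain
\begin{equation}\label{eqn:telescope}
\sum_{z\in\Cl}\Delta_z(u,y)=\tau(u,y)\qquad\text{on the event }u\in\Cl.
\end{equation}
Finally, let $\Late(u,y)$ be the event that $u,y\in\Cl$ and that either $u\preceq y$ or $u\notin D_y$. In words, the visit of $u$ is not over when $y$ is discovered.

\begin{lem}\label{lem:dfs}
Let $u,y$ be vertices and let $h$ be adapted. Then
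\begin{equation}\label{eqn:lca}
\E\sum_{z\in\Cl}h(z)\Delta_z(u,y)=\E[h(u\wedge y);\,u,y\in\Cl]\le2\,\E[h(u\wedge y);\,\Late(u,y)].
\end{equation}
On the event $y\in\Cl$, for every $\F_y$-measurable set $Z$ of ancestors of $y$,
\begin{equation}\label{eqn:attach}
\Prob\big(\Late(u,y),\ u\wedge y\in Z\ \big|\ \F_y\big)\le\max_{z\in Z}a_u(z),
\end{equation}
where an empty maximum is $0$. Consequently,
\begin{equation}\label{eqn:max}
\E\sum_{z\in\Cl}h(z)\Delta_z(u,y)\le2\,\E[h^*(y)\,\ell_u(y)].
\end{equation}
\end{lem}

\begin{proof}
Condition on $\F_z$, with $z\in\Cl$. By Observation \ref{obs:markov}, the event $\{u,y\in\Cl,\ u\wedge y=z\}$ occurs exactly when $u$ and $y$ are connected in $\Gamma\setminus D_z$ but not in $\Gamma\setminus(D_z\cup\{z\})$. Its conditional probability is thus $\Delta_z(u,y)$. This gives the equality in Display \ref{eqn:lca}.

Given $\F_z$, this event depends only on the states of the edges. Suppose that it occurs. If $z\in\{u,y\}$, then $\Late(u,y)$ holds. Otherwise $z$ has exactly two edges in $\Gamma\setminus D_z$, by Condition \ref{eqn:cubic}. One leads to the cluster of $u$ in $\Gamma\setminus(D_z\cup\{z\})$, and the other to that of $y$. With probability $1/2$ the second edge comes first in the ordering at $z$, and then $\Late(u,y)$ holds. This gives the inequality in Display \ref{eqn:lca}.

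We turn to Inequality \ref{eqn:attach}, and may assume that $Z\ne\emptyset$. If $u\preceq y$, the event requires $u\in Z$, in which case the right-hand side is $1$. If $u\in D_y$ is not an ancestor of $y$, the event is impossible. So let $u\notin D_y$. Let $w$ be the last vertex of $Z$ on the branch to $y$, and note that $u\notin D_w$.

For a set $E$ of edges, let $f(E)$ be the probability that, in an independent percolation, $u$ is joined to an ancestor of $w$ by open edges of $E$. Let $E_y\subseteq E_w$ be the sets of edges still uninspected at the discovery of $y$ and of $w$, respectively. On our event, the tree path from $u\wedge y$ to $u$ is inspected after $y$ is discovered, so it lies in $E_y$. Hence the conditional probability is at most
\[
f(E_y)\le f(E_w)\le a_u(w).
\]

Inequality \ref{eqn:max} follows by bounding $h(u\wedge y)$ by the $\F_y$-measurable variable $h^*(y)$, and taking for $Z$ the set of all ancestors of $y$.
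\end{proof}

\subsection{Proof of Proposition \ref{prop:switch}}

\begin{proof}[Proof of Item (1)]
Let $X:=a_u(u\wedge y)$ if $u,y\in\Cl$, and $X:=0$ otherwise. Take expectations in Equation \ref{eqn:telescope}, and condition the term of index $z$ on $\F_z$. Together with Display \ref{eqn:lca}, this gives the identity
\begin{equation}\label{eqn:identity}
\tau(x,u)\tau(u,y)=\E\sum_{z\in\Cl}1_{u\in\Cl\setminus D_z}\Delta_z(u,y)=\E\sum_{z\in\Cl}a_u(z)\Delta_z(u,y)=\E X.
\end{equation}
The lower bound in Item (1) is now Inequality \ref{eqn:max} with $h=a_u$.

For the upper bound, fix $0<\alpha<1$ and put $P_\alpha:=\Prob(\ell_u(y)>\alpha)$. Let $\mathcal Z$ be the set of $z\in\Cl$ with $a_u(z)>\alpha\ge\ell_u(z^-)$. The event $z\in\mathcal Z$ belongs to $\F_z$ and implies $u\notin D_z$. Moreover, $\ell_u(y)>\alpha$ if and only if $y\in\Cl_z$ for some $z\in\mathcal Z$, and this $z$ is unique. Let
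\[
\mathcal A:=\{\exists z\in\mathcal Z:\ y\in\Cl_z\text{ and }u\in\Cl\setminus D_z\}.
\]
Given $\F_z$, the events $y\in\Cl_z$ and $u\in\Cl$ are increasing in the uninspected edges. Applying Harris' inequality and summing over $z$, we get
\begin{equation}\label{eqn:Alower}
\Prob(\mathcal A)\ge\alpha P_\alpha.
\end{equation}

Next, we split $\mathcal A\cap\{X\le\alpha/4\}$ into two parts according to the value of $\ell_u(u\wedge y)$. On the part where $\ell_u(u\wedge y)\le\alpha$, the vertex $u\wedge y$ is a strict ancestor of $z$. Then $u$ lies outside $D_z\cup\Cl_z\supseteq D_y$, so $\Late(u,y)$ holds. To the part where $\ell_u(u\wedge y)>\alpha$ we apply Display \ref{eqn:lca}, with $h$ the indicator of $\{\ell_u>\alpha,\ a_u\le\alpha/4\}$. Adding the two parts,
\[
\Prob(\mathcal A,\ X\le\alpha/4)\le2\,\Prob\big(\ell_u(y)>\alpha,\ \Late(u,y),\ a_u(u\wedge y)\le\alpha/4\big)\le\frac\alpha2P_\alpha.
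\]
The last step is Inequality \ref{eqn:attach} for $Z=\{w\preceq y:a_u(w)\le\alpha/4\}$.

Comparing with Inequality \ref{eqn:Alower}, we find $\alpha P_\alpha\le2\,\Prob(4X>\alpha)$. Therefore
\[
\E[\ell_u(y)^2]=2\int_0^1\alpha P_\alpha\,d\alpha\le4\int_0^\infty\Prob(4X>\alpha)\,d\alpha=16\,\E X,
\]
and we conclude by Equation \ref{eqn:identity}.
\end{proof}

For the other two items we restart the search. For $z\preceq y$ let
\[
\ell^z_v(y):=\max_{z\preceq w\preceq y}\Prob(v\in\Cl_z\setminus D_w\mid\F_w),
\]
and let $\ell_v^z(y):=0$ if $y\notin\Cl_z$. For $v,y\notin D_z$, this is the variable $\ell_v(y)$ of the search in $\Gamma\setminus D_z$ rooted at $z$; otherwise it is zero. Observation \ref{obs:markov} and Item (1) give
\begin{equation}\label{eqn:restartMean}
\E[\ell^z_v(y)^2\mid\F_z]\le16\,\Prob(v\in\Cl_z\mid\F_z)\,\tau(v,y)\qquad(z\in\Cl).
\end{equation}
We also have
\begin{equation}\label{eqn:restart}
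\ell_v(y)\le\ell_v(z^-)+\ell_v^z(y)\qquad(z\preceq y).
\end{equation}
To see this, we bound $a_v(w)$ for each $w\preceq y$. If $w$ is a strict ancestor of $z$, then $a_v(w)\le\ell_v(z^-)$. So let $z\preceq w$. If $v\in\Cl\setminus D_w$, then either $v\in\Cl_z\setminus D_w$, or $\Late(v,w)$ holds and $v\wedge w$ is a strict ancestor of $z$. Given $\F_w$, the first alternative has probability at most $\ell_v^z(y)$. The second has probability at most $\ell_v(z^-)$, by Inequality \ref{eqn:attach}.

\begin{proof}[Proof of Item (2)]
We argue by induction, starting from $C_1=16$. Let $k\ge2$ and put $F_j:=\prod_{i\ne j}\ell_{u_i}^2$. This function is adapted and is nondecreasing along branches. We claim that
\begin{equation}\label{eqn:pathwise}
\prod_{i=1}^k\ell_{u_i}(y)^2\le4^k\sum_{j=1}^k\sum_{z\in\Cl}\big(F_j(z)-F_j(z^-)\big)\,\ell^z_{u_j}(y)^2.
\end{equation}
We may assume that the left-hand side is positive. Let $z_i$ be the first ancestor of $y$ with $\ell_{u_i}(z_i)\ge\ell_{u_i}(y)/2$, and choose $j$ so that $z_i\preceq z_j$ for all $i$. For every $z\preceq z_j$, Inequality \ref{eqn:restart} gives $\ell^z_{u_j}(y)\ge\ell_{u_j}(y)/2$. The increments of $F_j$ at these vertices add up to $F_j(z_j)\ge4^{1-k}F_j(y)$. This proves the claim.

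By Inequality \ref{eqn:restartMean}, the expectation of the $j$-th inner sum in Inequality \ref{eqn:pathwise} is at most
\[
16\,\tau(u_j,y)\,\E\sum_{z\in\Cl}\big(F_j(z)-F_j(z^-)\big)1_{u_j\in\Cl_z}=16\,\tau(u_j,y)\,\E[F_j(u_j)].
\]
The induction hypothesis applies to $\E[F_j(u_j)]$. We obtain Item (2) with $C_k=16\cdot4^kC_{k-1}$.
\end{proof}

\begin{proof}[Proof of Item (3)]
Let $h(z):=1_{z\in\Cl}\,\E[\ell_u(v)^21_{v\notin D_z}\mid\F_z]$. By Item (1), and by Equation \ref{eqn:telescope} and Inequality \ref{eqn:max} for the pair $(v,y)$,
\begin{equation}\label{eqn:three}
\begin{aligned}
\tau(x,u)\tau(u,v)\tau(v,y)&\le2\,\E[\ell_u(v)^2]\,\tau(v,y)\\
&=2\,\E\sum_{z\in\Cl}h(z)\Delta_z(v,y)\le4\,\E[h^*(y)\,\ell_v(y)].
\end{aligned}
\end{equation}
It remains to bound $h(z)$ for $z\in\Cl$. Let $R_z$ consist of $z$ and of the vertices $w\in\Cl\setminus D_z$ whose parent lies in $D_z$. Then $\Cl\setminus D_z$ is the disjoint union of the sets $\Cl_w$ with $w\in R_z$. The parent of such a $w$, if it has one, is an ancestor of $z$. So Inequality \ref{eqn:restart} gives
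\[
\ell_u(v)^21_{v\notin D_z}\le2\,\ell_u(z)^2\,1_{v\in\Cl\setminus D_z}+2\sum_{w\in R_z}\ell_u^w(v)^2.
\]
The event $w\in R_z$ belongs to $\F_w$, and on this event $z$ is discovered no later than $w$. We can therefore condition on $\F_w$ first and use Inequality \ref{eqn:restartMean}. Since $\sum_{w\in R_z}1_{u\in\Cl_w}=1_{u\in\Cl\setminus D_z}$, we get
\[
h(z)\le2\,\ell_u(z)^2a_v(z)+32\,\tau(u,v)\,a_u(z).
\]
Hence $h^*(y)\le2\ell_u(y)^2\ell_v(y)+32\tau(u,v)\ell_u(y)$. Inserting this in Inequality \ref{eqn:three} proves Item (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
By monotone convergence we may assume that the graph is finite. The variable $N:=\sum_u\sigma(u)\ell_u(y)^2$ vanishes unless $x\lra y$, so $(\E N)^2\le\tau(x,y)\,\E[N^2]$. Bound $\E N$ from below by Item (1), and $\E[N^2]$ from above by Item (2). The resulting constant is $4\cdot2\cdot C_2=2^{15}$.
\end{proof}

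\section{Level sets of the two-point function}\label{section:level}

We return to the transitive graph $\Gamma$ and the unimodular group $G$. Fix $1<q<2$. For $0<p<p_c$ and $s\in\{1,\frac12,\frac14,\dots\}$, let
\[
U_s:=\{g\in G:s\le\tau(g)<2s\},\qquad \Lambda(p):=\max_s\ s^q|U_s|.
\]
Since $s|U_s|\le\chi_p<+\infty$, each $U_s$ is compact and open, the maximum is attained, and $1\le\Lambda(p)\le\chi_p$.

\begin{dfn}
A value $t$ of $s$ that attains the maximum is called a \emph{dominant level}. Given such a level, we write
\[
U:=U_t,\qquad n:=|U|,\qquad m:=tn.
\]
\end{dfn}

The goal of this section is the following.

\begin{prop}\label{prop:level}
There exists $k$, depending only on $q$, such that for every dominant level we have $|U\cap bH|\ge n/k$ for some $k$-small subgroup $H\le G$ and some $b\in G$.
\end{prop}

We first record what maximality says about the other levels.

\begin{lem}\label{lem:level}
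There exists $M$, depending only on $q$, such that for every dominant level $t$:
\begin{enumerate}
\item for every $\lambda>0$,
\[
|\{\tau\ge\lambda t\}|\le M\lambda^{-q}n,\qquad \int_{\{\tau\ge\lambda t\}}\tau\le M\lambda^{1-q}m;
\]
\item for every $w\in G$ and every measurable $F\subseteq G$ with $|F|\le n$,
\[
\int_F\tau(w,u)\,du\le Mm,\qquad\int_F\tau(w,u)^2\,du\le Mt^{q-1}m.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We have $|U_s|\le(t/s)^qn$ for every level $s$. Item (1) follows by summing $|U_s|$ and $2s|U_s|$ over the levels $s>\lambda t/2$. The resulting series are geometric, and $q>1$.

For Item (2) we may take $w=id$, by left invariance. The part of $F$ where $\tau<t$ contributes at most $m$ to the first integral, and at most $tm\le t^{q-1}m$ to the second. The rest of the first integral is bounded by Item (1). The rest of the second is at most $\sum_s4s^2|U_s|\le4t^{q-1}m\sum_ss^{2-q}$, and this series converges because $q<2$.
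\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:level}]
Apply Theorem \ref{thm:ineq} with $x=o$, taking for $\sigma$ the indicator of the vertex set $Uo$. Take square roots, sum over $y$, and use the Cauchy--Schwarz inequality. This gives
\[
\Big(\chi_p\int_U\tau\Big)^2\le2^{15}\chi_p^2\int_U\int_U\tau(u)\tau(u,v)\,du\,dv.
\]
Since $t\le\tau<2t$ on $U$, we obtain
\[
\int_U\int_U\tau(u^{-1}v)\,du\,dv\ge3c\,nm,\qquad\text{where }c:=2^{-16}/3.
\]
The pairs with $\tau(u^{-1}v)<ct$ contribute at most $c\,nm$. Choose $\lambda=\lambda(q)$ with $M\lambda^{1-q}\le c$. By Lemma \ref{lem:level}(1), the pairs with $\tau(u^{-1}v)\ge\lambda t$ also contribute at most $c\,nm$.

The remaining pairs therefore have measure at least $c\,nm/(\lambda t)=cn^2/\lambda$. For them $u^{-1}v$ lies in $Y:=\{\tau\ge ct\}$, and $|Y|\le Mc^{-q}n$. Corollary \ref{cor:approx} now applies, with $K$ depending only on $q$.
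\end{proof}

\section{A uniform Harnack inequality}\label{section:harnack}

Inequality \ref{eqn:harris} gives $\tau(ug)\ge\tau(g)\tau(u)$, with a factor that deteriorates as $g$ gets longer. We now show that, for most points $u$ of a dominant level set, the factor can be made independent of $g$.

\begin{prop}\label{prop:harnack}
For each $\delta>0$ there exists $0<\eta\le1/2$, depending only on $q$ and $\delta$, such that the following holds. Let $t$ be a dominant level and let $g\in G$ satisfy $t^{q-1}\le\eta\,\tau(g)^6$. Then
\[
|\{u\in U:\tau(ug)<\eta t\}|\le\delta n.
\]
\end{prop}

\begin{proof}
Below, $C$ denotes constants that depend only on $q$. Let $W$ be the set in the statement, and suppose that $|W|>\delta n$. Put
\[
V:=Wg,\qquad\kappa:=\tau(g),\qquad\mathcal E:=\frac1{nm}\int_V\int_V\tau(v,v')\,dv\,dv'.
\]
By unimodularity $|V|=|W|\le n$. Hence Lemma \ref{lem:level}(2) applies to both $V$ and $W$, and $\mathcal E\le M$.

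Take the variables of Proposition \ref{prop:switch} with $x=o$, and define
\[
N(y):=\int_W\ell_u(y)^2\,\ell_{ug}(y)^2\,du.
\]
We integrate over $y\in Y$, where $Y$ is either $G$ or $V$. Let
\[
\phi(w):=\int_Y\tau(w,y)\,dy,\qquad\Phi:=\sup_w\phi(w).
\]

\begin{claim}\label{claim:first}
We have $\displaystyle 8\int_Y\E[N(y)]\,dy\ge\kappa\Big(t\int_V\phi-C\sqrt\eta\,m\Phi\Big)$.
\end{claim}

Let $u\in W$ and $v=ug$. Then $\tau(u,v)=\kappa$, $t\le\tau(u)<2t$ and $\tau(v)<\eta t$. By the Cauchy--Schwarz inequality and Proposition \ref{prop:switch}(1),
\[
\int_Y\E[\ell_u(y)\ell_v(y)]\,dy\le16\sqrt{\tau(u)\phi(u)\,\tau(v)\phi(v)}\le16\sqrt{2\eta}\,t\Phi.
\]
The claim follows by integrating Proposition \ref{prop:switch}(3) over $y\in Y$ and $u\in W$.

\begin{claim}\label{claim:second}
We have $\displaystyle\int_Y\E[N(y)^2]\,dy\le C\kappa^2m^2\Phi\,\big(\eta+\sqrt{\mathcal E}\big)$.
\end{claim}

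By Proposition \ref{prop:switch}(2) with $k=4$, the left-hand side is at most
\[
C_4\Phi\sum\int_W\int_W\tau(w_1)\,\tau(w_1,w_2)\,\tau(w_2,w_3)\,\tau(w_3,w_4)\,du\,du',
\]
where the sum runs over the $24$ orderings $(w_1,\dots,w_4)$ of the four symbols $u,ug,u',u'g$. Call $\{u,ug\}$ and $\{u',u'g\}$ the two \emph{couples}. By symmetry we may assume that $w_1$ belongs to the first couple. There are three cases.
\begin{enumerate}
\item \emph{$w_2$ belongs to the second couple.} Then at least two of the three steps $(w_i,w_{i+1})$ pass from one couple to the other. By Inequality \ref{eqn:harris}, each such step has $\tau(w_i,w_{i+1})\le\kappa^{-2}\tau(u,u')$. Also $\tau(w_1)\le2t$. By Lemma \ref{lem:level}(2) and the assumption on $t$, the double integral is at most
\[
2t\kappa^{-4}\int_W\int_W\tau(u,u')^2\,du\,du'\le2M\kappa^{-4}t^{q-1}m^2\le2M\eta\,\kappa^2m^2.
\]
\item \emph{$(w_1,w_2)=(ug,u)$.} The first and third steps each give a factor $\kappa$, and $\tau(w_1)<\eta t$. The integral of $\tau(u,w_3)$ over $u'$ is at most $Mm$. The double integral is thus at most $M\eta\,\kappa^2m^2$.
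\item \emph{$(w_1,w_2)=(u,ug)$.} The double integral is at most $2t\kappa^2\int_V\int_F\tau$, where $F$ is $V$ or $W$. Since $\tau$ is positive semidefinite,
\[
\int_V\int_F\tau\le\Big(\int_V\int_V\tau\Big)^{1/2}\Big(\int_F\int_F\tau\Big)^{1/2}\le\sqrt{M\mathcal E}\,nm.
\]
This gives the bound $2\sqrt{M\mathcal E}\,\kappa^2m^2$.
\end{enumerate}
Claim \ref{claim:second} follows.

The variable $N(y)$ vanishes unless $o\lra y$, and $\int_Y\Prob(o\lra y)\,dy=\phi(id)$. Combine the two claims by the Cauchy--Schwarz inequality. The factor $\kappa^2$ cancels, and we are left with
\begin{equation}\label{eqn:CS}
\Big(t\int_V\phi-C\sqrt\eta\,m\Phi\Big)_+^2\le C\,\phi(id)\,\Phi\,m^2\big(\eta+\sqrt{\mathcal E}\big).
\end{equation}

First take $Y=G$. Then $\phi$ is the constant $\chi_p$, and $t|V|\ge\delta m$. Inequality \ref{eqn:CS} gives
\[
(\delta-C\sqrt\eta)_+^2\le C\big(\eta+\sqrt{\mathcal E}\big).
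\]
So there is $c=c(q,\delta)>0$ such that $\mathcal E\ge c$ whenever $\eta$ is small enough in terms of $q$ and $\delta$.

Next take $Y=V$. Then $t\int_V\phi=\mathcal Em^2\ge cm^2$ and $\Phi\le Mm$. Moreover, $\phi(id)=\int_V\tau\le\eta m$ by the definition of $W$. Inequality \ref{eqn:CS} gives
\[
(c-C\sqrt\eta)_+^2\le C\eta.
\]
This is false when $\eta$ is small enough in terms of $q$ and $\delta$, which proves the proposition.
\end{proof}

Proposition \ref{prop:harnack} requires the dominant level to be small. For levels that stay bounded below, a standard use of uniqueness of the infinite cluster is enough.

\begin{lem}\label{lem:soft}
For each $r$ and $\epsilon>0$ there exist $R$ and $p_0<p_c$, which may depend on $\Gamma$, such that
\[
\tau(ug)\ge\tau(u)-\epsilon\qquad\text{whenever }p_0\le p<p_c,\ \|g\|\le r\text{ and }\|u\|>R.
\]
\end{lem}

\begin{proof}
Let $B_j$ and $S_j$ be the ball and the sphere of radius $j$ around $o$. After translating by $u^{-1}$, we have to show that $\tau(x,v)\ge\tau(x,o)-\epsilon$ for all vertices $v\in B_r$ and $x\notin B_R$.

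Let $\theta:=\Prob_{p_c}(\#\Cl=+\infty)$, and choose $j>r$ with $\Prob_{p_c}(o\lra S_j)\le\theta+\epsilon/3$. For $R>j$, let $\mathcal D$ be the event that two distinct clusters of the configuration restricted to $B_R$ meet both $B_j$ and $S_R$. By Fact \ref{fact:perc}(3), we can fix $R$ with $\Prob_{p_c}(\mathcal D)<\epsilon/3$. By continuity, we can then choose $p_0<p_c$ such that
\[
\Prob_p(\mathcal D)\le\epsilon/3,\qquad\Prob_p(v\lra S_R)\ge\theta-\epsilon/3\qquad(p_0\le p\le p_c,\ v\in B_r).
\]

Let $\pi:=\Prob_p(x\lra B_j)$. The events $x\lra B_j$ and $o\lra S_j$ depend on disjoint sets of edges, so $\tau(x,o)\le\pi(\theta+\epsilon/3)$. On the other hand, if $x\lra B_j$ and $v\lra S_R$, and $\mathcal D$ fails, then $x\lra v$. Harris' inequality gives
\[
\tau(x,v)\ge\pi(\theta-\epsilon/3)-\epsilon/3\ge\tau(x,o)-\epsilon.\qedhere
\]
\end{proof}

\section{The triangle condition}\label{section:proof}

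\begin{prop}\label{prop:final}
Let $1<q<2$. Let $k=k(q)$ be as in Proposition \ref{prop:level}, and let $d_k$ be as in Lemma \ref{lem:index}. If $\dim\Gamma>d_k$, then $\sup_{p<p_c}\Lambda(p)<+\infty$.
\end{prop}

\begin{proof}
Let $\delta:=1/(2k)$, and let $\eta=\eta(q,\delta)$ be as in Proposition \ref{prop:harnack}. Fix an integer $r>M\eta^{-q}/\delta$, where $M$ is as in Lemma \ref{lem:level}. Suppose that $\Lambda$ is unbounded.

\begin{claim}\label{claim:final}
There exist $p<p_c$ and a dominant level $t$ such that, for every $g$ with $\|g\|\le r$, the set $W_g:=\{u\in U:\tau(ug)<\eta t\}$ has measure at most $\delta n$.
\end{claim}

Take $p_i<p_c$ with $\Lambda(p_i)\to+\infty$. Let $t_i$ be a dominant level for $p_i$, and let $n_i$ be the measure of its level set. Since $\Lambda(p_i)\le\chi_{p_i}$ and $\Lambda(p_i)\le n_i$, we have $p_i\to p_c$ and $n_i\to+\infty$. We may assume that $p_i\ge p_c/2$ for all $i$.

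If $\inf_it_i=0$, then some $i$ satisfies $t_i^{q-1}\le\eta\,(p_c/2)^{6r}$. Proposition \ref{prop:harnack} then applies to every $g$ with $\|g\|\le r$.

If $t_*:=\inf_it_i>0$, apply Lemma \ref{lem:soft} with $\epsilon=t_*/2$. For large $i$, every $u\in U$ with $\|u\|>R$ satisfies $\tau(ug)\ge t_i/2\ge\eta t_i$. Hence $|W_g|\le\#B(o,R)$, which is at most $\delta n_i$ for large $i$. This proves the claim.

Fix $p$ and $t$ as in the claim, and take $H$ and $b$ as in Proposition \ref{prop:level}. Then $|U\cap bH|\ge2\delta n$. Since $\dim\Gamma>d_k$, Lemma \ref{lem:index} shows that $H$ has infinite index. It also provides $g_1,\dots,g_r$ with $\|g_i\|\le r$ such that the cosets $Hg_i$ are distinct. The sets
\[
\big((U\cap bH)\setminus W_{g_i}\big)\,g_i\ \subseteq\ bHg_i\qquad(i=1,\dots,r)
\]
are disjoint. Each has measure at least $\delta n$ and lies in $\{\tau\ge\eta t\}$. Lemma \ref{lem:level}(1) now gives $r\delta n\le M\eta^{-q}n$, contrary to the choice of $r$.
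\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lq}]
By Fact \ref{fact:perc}(4), we may assume that we are in the unimodular case. Denote the given exponent by $q'>1$. Choose $1<q<\min(q',2)$ and put $d(q'):=d_{k(q)}$. For every $p<p_c$,
\[
\sum_x\tau_p(o,x)^{q'}\le\sum_s(2s)^{q'}|U_s|\le2^{q'}\Lambda(p)\sum_ss^{q'-q},
\]
where $s$ runs over $\{1,\frac12,\frac14,\dots\}$. If $\dim\Gamma>d(q')$, the right-hand side is bounded in $p$ by Proposition \ref{prop:final}. We let $p\nearrow p_c$ and use Fact \ref{fact:perc}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Again we may assume that we are in the unimodular case. Let $d_0:=d(3/2)$ and $p=p_c$. H\"older's inequality and Young's convolution inequality on $G$ give
\[
\nabla_{p_c}=\int_G(\tau*\tau)\,\tau\le\|\tau*\tau\|_3\,\|\tau\|_{3/2}\le\|\tau\|_{3/2}^3.
\]
This is finite by Theorem \ref{thm:lq}.
\end{proof}

\begin{thebibliography}{DMPS26}

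\bibitem[AB87]{AB87} M.~Aizenman and D.~J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.}, 108:489--526, 1987.

\bibitem[ADC21]{ADC21} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi_4^4$ models. \emph{Ann. of Math.}, 194:163--235, 2021.

\bibitem[Aiz82]{Aiz82} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. I, II. \emph{Comm. Math. Phys.}, 86:1--48, 1982.

\bibitem[AN84]{AN84} M.~Aizenman and C.~M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Statist. Phys.}, 36:107--143, 1984.

\bibitem[BA91]{BA91} D.~J. Barsky and M.~Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.}, 19:1520--1536, 1991.

\bibitem[BGT12]{BGT12} E.~Breuillard, B.~Green, and T.~Tao. The structure of approximate groups. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 116:115--221, 2012.

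\bibitem[BK89]{BK89} R.~M. Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.}, 121:501--505, 1989.

\bibitem[BLPS99]{BLPS99} I.~Benjamini, R.~Lyons, Y.~Peres, and O.~Schramm. Group-invariant percolation on graphs. \emph{Geom. Funct. Anal.}, 9:29--66, 1999.

\bibitem[BS96]{BS96} I.~Benjamini and O.~Schramm. Percolation beyond $\Z^d$, many questions and a few answers. \emph{Electron. Comm. Probab.}, 1:71--82, 1996.

\bibitem[Car15]{Car15} P.~K. Carolino. \emph{The structure of locally compact approximate groups}. PhD thesis, University of California, Los Angeles, 2015.

\bibitem[CS25]{CS25} I.~Choi and D.~Seo. Percolation in acylindrically hyperbolic groups. arXiv preprint, 2025.

\bibitem[DMPS26]{DMPS26} H.~Duminil-Copin, A.~Markar, R.~Panis, and G.~Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438, 2026.

\bibitem[DT16]{DT16} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.}, 343:725--745, 2016.

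\bibitem[EH23]{EH23} P.~Easo and T.~Hutchcroft. The critical percolation probability is local. arXiv preprint, 2023.

\bibitem[FH17]{FH17} R.~Fitzner and R.~van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.}, 22: Paper No. 43, 2017.

\bibitem[GHS70]{GHS70} R.~B. Griffiths, C.~A. Hurst, and S.~Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.}, 11:790--795, 1970.

\bibitem[GKN92]{GKN92} A.~Gandolfi, M.~S. Keane, and C.~M. Newman. Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses. \emph{Probab. Theory Related Fields}, 92:511--527, 1992.

\bibitem[Gla24]{Gla24} N.~Gladkov. Percolation inequalities and decision trees. arXiv preprint, 2024.

\bibitem[Gro81]{Gro81} M.~Gromov. Groups of polynomial growth and expanding maps. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 53:53--73, 1981.

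\bibitem[Har60]{Har60} T.~E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.}, 56:13--20, 1960.

\bibitem[HH21]{HH21} J.~Hermon and T.~Hutchcroft. No percolation at criticality on certain groups of intermediate growth. \emph{Int. Math. Res. Not.}, 2021.

\bibitem[HS90]{HS90} T.~Hara and G.~Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.}, 128:333--391, 1990.

\bibitem[HT25]{HT25} T.~Hutchcroft and M.~Tointon. Non-triviality of the phase transition for percolation on finite transitive graphs. \emph{J. Eur. Math. Soc.}, 2025.

\bibitem[Hut19]{Hut19} T.~Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.}, 29:766--810, 2019.

\bibitem[Hut20a]{Hut20a} T.~Hutchcroft. Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs. \emph{J. Amer. Math. Soc.}, 33:1101--1165, 2020.

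\bibitem[Hut20b]{Hut20b} T.~Hutchcroft. Locality of the critical probability for transitive graphs of exponential growth. \emph{Ann. Probab.}, 48:1352--1371, 2020.

\bibitem[Hut22]{Hut22} T.~Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. \emph{J. Stat. Phys.}, 189: Paper No. 6, 2022.

\bibitem[Koz11]{Koz11} G.~Kozma. Percolation on a product of two trees. \emph{Ann. Probab.}, 39:1864--1895, 2011.

\bibitem[OAI26a]{OAI26a} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem[OAI26b]{OAI26b} OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem[Sch01]{Sch01} R.~H. Schonmann. Multiplicity of phase transitions and mean-field criticality on highly non-amenable graphs. \emph{Comm. Math. Phys.}, 219:271--322, 2001.

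\bibitem[Tao08]{Tao08} T.~Tao. Product set estimates for non-commutative groups. \emph{Combinatorica}, 28:547--594, 2008.

\bibitem[TT21]{TT21} R.~Tessera and M.~Tointon. A finitary structure theorem for vertex-transitive graphs of polynomial growth. \emph{Combinatorica}, 41:263--298, 2021.

\end{thebibliography}

\end{document}
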